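# Linear Quotients of the Class Field Towers of 3-Manifolds and Knotted Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Iterating the maximal elementary abelian $p$-cover of a closed orientable 3-manifold $M$ produces a tower whose deck group $G$ is the pro-$p$ completion of $\pi_1(M)$. Conjectures of Fontaine, Mazur and Boston say that the corresponding group for a number field has no infinite linear quotient. We prove that for 3-manifolds the opposite holds without exception: whenever $G$ is infinite, an open subgroup has a representation in $SL_2$ of a local field with infinite image. For odd $p$ the subgroup can be $G$ itself, and the field has characteristic zero if $M$ is irreducible and not Haken. There are applications to knotted trivalent graphs and to Poincaré duality groups of dimension three.

**AMS Subject Classification.** Primary: 57M10. Secondary: 57M12, 20E18, 11R37, 57P10.

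## 1. Introduction

All our 3-manifolds are closed, connected and orientable. Fix a prime $p$. A local field will mean a finite extension of $\mathbb Q_p$ or of $\mathbb F_p((t))$, and $\mathbb Z_p$ is the ring of $p$-adic integers. Representations of pro-$p$ groups are continuous and finite-dimensional. We call a representation *infinite* if its image is infinite.

Given a 3-manifold $M$, set $M_0=M$ and let $M_{i+1}$ be the cover of $M_i$ with deck group $H_1(M_i;\mathbb F_p)$. The inverse limit of the deck groups of the covers $M_i\to M$ is the pro-$p$ completion of $\pi_1(M)$, which we denote by $G=G_p(M)$. Its minimal number of generators is $d_p(M)=\dim H_1(M;\mathbb F_p)$.

**Remark.** If $G$ is finite, it acts freely on a mod $p$ homology sphere, so it is cyclic or generalized quaternion. Thus $G$ is infinite when $d_p(M)\ge 3$, and also when $p$ is odd and $d_p(M)=2$.

There is a branched version. Let $\Gamma$ be a trivalent graph without bridges in a homology 3-sphere $M$. Let $G(\Gamma)$ be the pro-2 completion of the quotient of $\pi_1(M-\Gamma)$ by the squares of the meridians. The maximal abelian quotient of $G(\Gamma)$ is $(\mathbb Z/2)^{b_1(\Gamma)}$. The corresponding branched cover $\tilde M$ is a manifold, and $G_2(\tilde M)$ is an open subgroup of $G(\Gamma)$. Sakuma [24] and Litherland [14] studied the homology of the abelian covers of this kind, which controls the next step of the tower. Our subject is the whole tower.

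The group $G$ is the analogue of the Galois group of the $p$-class field tower of a number field, a point of view developed by Reznikov [23]. In both settings the Golod–Shafarevich inequality shows that the group is usually infinite and not $p$-adic analytic; for 3-manifolds this is due to Lubotzky [15]. The central conjecture about the infinite groups that come from number fields is that of Fontaine and Mazur [10]: they have no infinite representation over $\mathbb Q_p$. Boston [1] extended the conjecture to include characteristic $p$.

Some 3-manifolds are known to behave differently. This happens if a cover in the tower has positive first Betti number, and it happens for suitable congruence covers of hyperbolic manifolds. See Calegari and Dunfield [3], Boston and Ellenberg [2], and Calegari and Emerton [4]. In those examples homology or geometry supplies the representation in advance. This leaves the question whether *any* 3-manifold has an infinite tower of the kind predicted for number fields. Our first theorem says that none does.

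**Theorem 7.1.** *Let $M$ be a 3-manifold and $p$ a prime such that $G=G_p(M)$ is infinite. Then some open subgroup of $G$ has an infinite representation in $SL_2(K)$ for some local field $K$. In particular, $G$ has an infinite representation over $K$.*

For odd primes no passage to a subgroup is needed, and the hypothesis can be read off from the first homology.

**Theorem 7.2.** *Let $p$ be odd and $d_p(M)\ge2$. Then there is an infinite representation $\rho\colon G_p(M)\to SL_2(K)$ for some local field $K$. If $M$ is irreducible and not Haken, then $K$ has characteristic zero, so $G_p(M)$ has an infinite $p$-adic analytic quotient. If all cyclic covers of $M$ of $p$-power degree are rational homology spheres, then $\rho$ is absolutely irreducible.*

The hypothesis is sharp, since $G$ is procyclic when $d_p(M)\le1$. The theorem may be contrasted with Luo's recent finiteness theorem [17] for two-dimensional $p$-adic representations of two-generator tower groups of imaginary quadratic fields.

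Irreducible representations of 3-manifold groups in $SL_2(\mathbb C)$ have been obtained from geometrization and gauge theory by Zentner [29] and by Ghosh, Sivek and Zentner [11]. Those methods do not make the traces congruent to 2 at a prime above $p$, as they must be for the representation to factor through $G$. We use neither method.

When $G$ is not itself analytic, the construction can be repeated.

**Theorem 7.3.** *Suppose that $G=G_p(M)$ is not $p$-adic analytic. Then $G$ has $p$-adic analytic quotients of arbitrarily large dimension, or some open subgroup of $G$ has an infinite representation in $SL_2$ of a local field of characteristic $p$.*

I have not been able to show that the field in Theorem 7.1 can always be taken to have characteristic zero. The argument given for Theorem 7.2 shows that it does have characteristic zero if every $M_i$ is irreducible and not Haken.

For knotted graphs we obtain a result that is independent of the embedding.

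**Theorem 7.4.** *Let $\Gamma$ be a trivalent graph without bridges, with $b_1(\Gamma)\ge5$, embedded in a homology 3-sphere. Then $G(\Gamma)$ has an infinite representation over a local field of residue characteristic 2.*

**Example 1.1.** The number 5 cannot be lowered. The graph $K_{3,3}$ has $b_1=4$, and by [14, Theorem 8.7] the 2-primary part of $H_1(\tilde M)$ is $\mathbb Z/2$ for every embedding. So $G(K_{3,3})$ always has order 32.

The last theorem concerns groups that are not known to come from manifolds. Their profinite and pro-$p$ completions were studied by Kochloukova and Zalesskii [13].

**Theorem 7.5.** *Let $\Pi$ be a Poincaré duality group of dimension 3 with infinitely many subgroups of finite index. Then some subgroup of finite index has a homomorphism with infinite image to $SL_2$ of a field. Consequently $\Pi$ contains a non-abelian free group, or has a subgroup of finite index that maps onto $\mathbb Z$.*

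We use the following notation for $2\times2$ matrices. We write $[u,v]=uv-vu$ and $\bar u=\operatorname{tr}u-u$, and $\operatorname{Ad}u$ denotes conjugation by $u$. When 2 is invertible, $u^0=\frac12(u-\bar u)$ is the traceless part of $u$. Over a field of characteristic other than 2, the form $\operatorname{tr}(uv)$ is non-degenerate on $\mathfrak{sl}_2$, and the three brackets of the elements of a basis of $\mathfrak{sl}_2$ again form a basis.

## 2. Outline of the proof

The fundamental group of a 3-manifold has an *Artin presentation* $\langle x_1,\dots,x_g\mid r_1,\dots,r_g\rangle$. This means that
$$(r_1x_1r_1^{-1})\cdots(r_gx_gr_g^{-1})=x_1\cdots x_g \tag{2.1}$$
in the free group. The fact is due to González-Acuña; see [27]. It comes from writing $M$ as integral surgery on the closure of a pure braid, with the $r_i$ as framed longitudes. We may assume that $g\ge3$, by adding generators that are also relators. We write $h_i=x_1\cdots x_i$, with $h_0=1$.

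The same presentation defines $G$ as a pro-$p$ group. Every open subgroup $N$ of $G$ is $G_p(M')$ for a finite cover $M'$ of $M$, so it too has an Artin presentation. In particular,
$$\dim H^2(N;\mathbb F_p)\le\dim H^1(N;\mathbb F_p). \tag{2.2}$$

The $SL_2$-characters of the free group that are congruent to the trivial character are parametrized by a local ring $A$. Its dimension is at least $3g-2$, one of these dimensions coming from $\mathbb Z_p$. The relators impose $3g$ equations, and (2.1) makes three of them redundant. One therefore expects a one-dimensional set of solutions, that is, a solution over a local field. This is the count behind Casson's invariant. At a residually irreducible representation, counts of this kind are standard in deformation theory [20], [7]; see [22] for knot groups. At the trivial representation the count does not apply directly, because $A$ is singular there and the redundancy degenerates.

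We repair the count by partly blowing up $A$. We express the relators through $3g-3$ elements $s_k$ of the fraction field of $A$, and we find one approximate representation at which all the $s_k$ are small. Krull's height theorem in $A[s_1,\dots,s_{3g-3}]$ then gives an exact solution. The $s_k$ play the part of the holonomy perturbations of gauge theory.

The ring $A$ is studied in §3, and in §4 we turn solutions into infinite representations. In §5 we construct the $s_k$ for odd $p$, using cohomology classes to build the approximate representation. In §6 we construct them for any $p$, using a free pro-$p$ subgroup. The theorems are proved in §7.

## 3. The trace ring

Let $\Phi$ be the free pro-$p$ group on $x_1,\dots,x_g$, and let $R=\mathbb Z_p[[X_i,Y_i,Z_i:1\le i\le g]]$. The kernel of $SL_2(R)\to SL_2(\mathbb F_p)$ is a pro-$p$ group. Hence
$$x_i\mapsto\begin{pmatrix}1+X_i&Y_i\\ Z_i&(1+Y_iZ_i)/(1+X_i)\end{pmatrix}$$
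defines a continuous homomorphism $\Phi\to SL_2(R)$. We use the same letter for an element of $\Phi$ and its image. A *word* is an element of the abstract group generated by the $x_i$.

Let $A\subset R$ be the closed $\mathbb Z_p$-algebra generated by the traces of words, and let $L$ be its fraction field. Let $D\subset M_2(R)$ be the $A$-span of the words. It is a Cayley–Hamilton algebra of the kind studied in [5].

**Lemma 3.1.** *The ring $A$ is a complete Noetherian local domain with residue field $\mathbb F_p$. Its maximal ideal $\mathfrak m$ is generated by $p$ and the elements $\operatorname{tr}u-2$, for $u$ a word. The algebra $D$ is a finitely generated $A$-module of rank 4 containing the image of $\Phi$. Trace and determinant map $D$ into $A$.*

**Proof.** The trace of every word is an integer polynomial in finitely many such traces $\tau_1,\dots,\tau_l$ [6, Proposition 1.4.1]. By compactness, $A$ is the image of the map $\mathbb Z_p[[T_1,\dots,T_l]]\to R$ sending $T_i$ to $\tau_i-2$. This proves the statements about $A$.

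We have $x_i^{-1}=\bar x_i$, $x_i^2=(\operatorname{tr}x_i)x_i-1$, and
$$uv+vu=(\operatorname{tr}u)v+(\operatorname{tr}v)u+\operatorname{tr}(uv)-\operatorname{tr}u\operatorname{tr}v .$$
So $D$ is spanned by the products $x_{i_1}\cdots x_{i_k}$ with $i_1<\dots<i_k$. It is therefore compact, and contains the image of $\Phi$. Traces lie in $A$ by definition. Determinants do too, because $\det(u+v)=\det u+\det v+\operatorname{tr}(u\bar v)$.

Finally, $1,x_1,x_2,x_1x_2$ form a basis of the matrix algebra over the fraction field of $R$. Pairing with this basis under the trace form shows that the coordinates of any element of $D$ lie in $L$. So $D$ has rank 4. ∎

**Lemma 3.2.** *We have $\dim A\ge3g-2$.*

**Proof.** Let $p,t_1,\dots,t_k$ be a system of parameters of $A$, so that $A$ is finite over $\mathbb Z_p[[t_1,\dots,t_k]]$. Consider gradients with respect to the $3g$ variables of $R$, as vectors over the fraction field of $R$. By the chain rule, the gradient of an element of $\mathbb Z_p[[t_1,\dots,t_k]]$ lies in the span of the gradients of the $t_i$. Differentiating a minimal polynomial shows that the same holds for every element of $A$, since the characteristic is zero.

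It is classical that the $3g-3$ rational functions
$$\operatorname{tr}x_1,\quad \operatorname{tr}x_2,\quad \operatorname{tr}x_1x_2,\qquad \operatorname{tr}x_i,\quad \operatorname{tr}x_1x_i,\quad \operatorname{tr}x_2x_i\quad(i\ge3)$$
are algebraically independent over $\mathbb Q$. Their gradients are thus linearly independent, and $k\ge3g-3$. ∎

Let $\mathcal O$ be $\mathbb Z_p$, or $\mathbb F_p[[t]]$ if $p$ is odd. A *specialization* is a continuous local homomorphism $\theta\colon R\to\mathcal O$. To give one is to choose matrices $\theta(x_i)\in SL_2(\mathcal O)$ congruent to 1 modulo the maximal ideal.

Let $A_\theta\subset L$ be the localization of $A$ at $A\cap\operatorname{Ker}\theta$. Then $\theta$ extends to $A_\theta$ and to $A_\theta D$, with values over the fraction field of $\mathcal O$. We call $s\in L$ *$\theta$-small* if $s\in A_\theta$ and $\theta(s)$ lies in the maximal ideal of $\mathcal O$.

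**Lemma 3.3.** *Let $z_1,z_2,z_3\in D$ be traceless, and suppose that the $\theta(z_k)$ are linearly independent. Then every traceless element of $A_\theta D$ is uniquely a linear combination of the $z_k$ with coefficients in $A_\theta$.*

**Proof.** The determinant of the matrix $(\operatorname{tr}z_kz_l)$ is not killed by $\theta$, so it is a unit of $A_\theta$. Thus the $z_k$ form a basis of the traceless part of $LD$, and Cramer's rule gives the coefficients. ∎

Call a prime $\mathfrak p$ of $A$ *one-dimensional* if $\dim A/\mathfrak p=1$. The next lemma is a form of the link between analytic spread and asymptotic prime divisors found by McAdam [21].

**Lemma 3.4.** *Let $s_1,\dots,s_{3g-3}$ be $\theta$-small, and let $B=A[s_1,\dots,s_{3g-3}]$. Then there is a prime $\mathfrak q$ of $B$, containing every $s_k$, such that $\mathfrak p=\mathfrak q\cap A$ is one-dimensional.*

**Proof.** We have $\theta(B)\subset\mathcal O$. The inverse image $\mathfrak n$ of the maximal ideal of $\mathcal O$ is a maximal ideal of $B$. It lies over $\mathfrak m$, has residue field $\mathbb F_p$, and contains the $s_k$.

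The ring $A$ is universally catenary [19, Theorem 29.4], and $B$ is a finitely generated $A$-algebra with the same fraction field. The dimension formula [19, Theorem 15.6] therefore gives $\operatorname{ht}\mathfrak n=\dim A\ge3g-2$. By Krull's height theorem, $B/(s_1,\dots,s_{3g-3})$ has positive dimension. This ring is a quotient of the local ring $A$, and we take $\mathfrak q$ to correspond to any of its primes with one-dimensional quotient. ∎

## 4. Representations from one-dimensional primes

Fix an Artin presentation of $G=G_p(M)$. Let $I$ be the two-sided ideal of $D$ generated by the $r_i-1$, and set $Q=D/I$. The ideal $I$ is a finitely generated $A$-module, so it is closed. We thus have a continuous homomorphism $G\to Q^\times$ whose image spans $Q$ over $A$.

Let $\mathfrak p$ be a one-dimensional prime. By Cohen's structure theorem, $A/\mathfrak p$ is finite over $\mathbb Z_p$ or $\mathbb F_p[[t]]$, so its fraction field $K_0$ is a local field. Choose a finite extension $K$ of $K_0$ such that, for $S=Q\otimes_AK$, the algebra $S/\operatorname{rad}S$ is a product of matrix algebras over $K$. Every finite-dimensional $S$-module is a continuous representation of $G$.

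**Lemma 4.1.** *Suppose that $S\ne0$.*

*(a) The algebra $S/\operatorname{rad}S$ is $K$, $K\times K$ or $M_2(K)$.*

*(b) A two-dimensional $S$-module on which $G$ does not act by scalars is a representation in $SL_2(K)$.*

*(c) If $G$ has infinite image in $(S/\operatorname{rad}S)^\times$, then it has an infinite representation in $SL_2(K)$. This is always so when $K$ has characteristic $p$.*

**Proof.** The Cayley–Hamilton identity holds for a linear combination of generators of $D$ with indeterminate coefficients. So every element of $S$ satisfies a monic quadratic equation over $K$. Hence $S/\operatorname{rad}S$ cannot contain three non-zero orthogonal idempotents, which proves (a).

In (b), if $u\in\Phi$ does not act as a scalar, its characteristic polynomial must be $X^2-(\operatorname{tr}u)X+1$. Such elements form the complement of a proper subgroup, so they generate $\Phi$. Thus all determinants are 1.

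In (c), $G$ acts with infinite image on some simple module. If this module has dimension 2, we apply (b). If it is a character $\chi$, we use $\chi\oplus\chi^{-1}$.

Finally, suppose that $K$ has characteristic $p$ and that $G$ acts on a simple module with finite image. Every $u\in\Phi$ then has 1 as an eigenvalue, so $\operatorname{tr}u-2\in\mathfrak p$. By Lemma 3.1, $\mathfrak p=\mathfrak m$, a contradiction. ∎

We now give two criteria for the existence of infinite representations.

**Lemma 4.2.** *Let $p$ be odd. Suppose that $I\subset\sum_ks_kD$, where $s_1,\dots,s_{3g-3}$ are $\theta$-small for some $\theta$. Then $G$ has an infinite representation in $SL_2$ of a local field.*

**Proof.** Take $B$, $\mathfrak q$ and $\mathfrak p$ from Lemma 3.4. Since $B=A+\mathfrak q$, we have $B/\mathfrak q=A/\mathfrak p$, and the map $D\to BD/\mathfrak qBD$ is onto. By hypothesis this map kills $I$. Hence $Q\otimes_AK_0$ maps onto $BD\otimes_BK_0$. The finitely generated $B$-module $BD$ has rank 4, so by Nakayama's lemma $\dim_KS\ge4$.

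By Lemma 4.1(c) we may assume that $K$ has characteristic zero. If $S/\operatorname{rad}S=M_2(K)$, we have an absolutely irreducible representation in $SL_2(K)$. It is infinite, because a finite group of odd order has no irreducible character of degree 2.

Otherwise all simple $S$-modules have dimension 1, and $\operatorname{rad}S\ne0$ because $\dim S\ge4$. There is then a non-split extension of one simple module by another. By Lemma 4.1(b) it is a representation in $SL_2(K)$, and by Maschke's theorem it is infinite. ∎

For $p=2$ we must also exclude finite irreducible images. The next lemma does this with an element of the second derived subgroup.

**Lemma 4.3.** *Let $F$ be a closed subgroup of $G$. Let $u\in\Phi$ map into the second derived subgroup of $F$, and suppose that $j=\operatorname{tr}u-2$ is non-zero. Suppose also that $I\subset j\sum_ks_kD$, where $s_1,\dots,s_{3g-3}$ are $\theta$-small for some $\theta$. Then one of the following holds.*

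*(i) $G$ has an infinite representation in $SL_2$ of a local field of characteristic $p$.*

*(ii) $G$ has a representation $\sigma$ over $\mathbb Q_p$ with $\sigma(F)$ infinite, and some open subgroup of $G$ has an infinite representation in $SL_2$ of a local field of characteristic zero.*

**Proof.** Take $B$, $\mathfrak q$ and $\mathfrak p$ from Lemma 3.4. We claim that $u\ne1$ in the localization $Q_{\mathfrak p}$. If not, then $f(u-1)\in I$ for some $f\in A-\mathfrak p$. Taking traces gives $fj\in j\mathfrak q$. Hence $f\in\mathfrak q\cap A=\mathfrak p$, a contradiction.

In particular $Q_{\mathfrak p}\neq0$, so $S\ne0$. If $p\in\mathfrak p$, Lemma 4.1(c) gives (i).

Suppose that $p\notin\mathfrak p$. By Krull's intersection theorem, $u\ne1$ in $T=Q_{\mathfrak p}/\mathfrak p^nQ_{\mathfrak p}$ for some $n$. The ring $A/\mathfrak p^n$ is finite over $\mathbb Z_p$, and $T=(Q/\mathfrak p^nQ)[1/p]$. So $T$ is a finite-dimensional $\mathbb Q_p$-algebra, and left multiplication gives a representation $\sigma\colon G\to T^\times$.

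The kernel $J$ of $T\to S/\operatorname{rad}S$ is a nilpotent ideal, so $1+J$ is a torsion-free nilpotent group. If $\sigma(F)$ were finite, it would embed in $(S/\operatorname{rad}S)^\times$, and hence in $GL_2(K)$. A finite $p$-subgroup of $GL_2$ in characteristic zero is monomial over the algebraic closure, and therefore metabelian. This would force $u=1$ in $T$. So $\sigma(F)$ is infinite.

If $G$ has infinite image in $(S/\operatorname{rad}S)^\times$, Lemma 4.1(c) completes the proof of (ii). Otherwise an open subgroup has infinite image in $1+J$. An infinite finitely generated nilpotent pro-$p$ group maps onto $\mathbb Z_p$, and $\mathbb Z_p$ embeds in $SL_2(\mathbb Q_p)$. ∎

## 5. The Artin identity at an odd prime

In this section $p$ is odd. Put $y_i=x_i^0$. These elements generate $D$ as an $A$-algebra. We first replace (2.1) by an exact linear identity.

**Lemma 5.1.** *The two-sided ideal $I$ has traceless generators $\gamma_1,\dots,\gamma_g$ such that*
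$$\sum_{i=1}^g[y_i,\gamma_i]=0. \tag{5.2}$$

**Proof.** Let $\mathfrak a$ be the two-sided ideal of $D$ generated by $\mathfrak m$ and the $y_i$. Every word is congruent to 1 modulo $\mathfrak a$. Since $y_iy_k+y_ky_i=\operatorname{tr}(y_iy_k)\in\mathfrak m$, we have $\mathfrak a^{g+1}\subset\mathfrak mD$. Set
$$I'=\mathfrak aI+I\mathfrak a,\qquad C=\sum_i[y_i,I],\qquad C'=\sum_i[y_i,I'].$$
The ideals $\mathfrak a$, $I$ and $I'$ are stable under $u\mapsto\bar u$, and hence under taking traceless parts. Clearly $C'\subset C\subset I'$ and $\mathfrak mC\subset C'$. The identity
$$[uv,n]=[u,vn]+[v,nu] \tag{5.3}$$
shows, by induction on the length of a monomial in the $y_i$, that $[D,I']\subset C'$.

For any matrices $u$ and $v$, and invertible $h$, we have
$$(uv)^0=\tfrac12(\operatorname{tr}v)u^0+\tfrac12(\operatorname{tr}u)v^0+\tfrac12[u^0,v^0],\qquad (huh^{-1})^0=u^0+[h,u^0h^{-1}]. \tag{5.4}$$
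It follows that if $u$, $v$ and $h$ are words and $u^0,v^0\in C$, then
$$(uv)^0\equiv u^0+v^0\quad\text{and}\quad(huh^{-1})^0\equiv u^0\pmod{C'}. \tag{5.5}$$

Now consider $\kappa_i=r_ix_ir_i^{-1}x_i^{-1}$. Drop the subscript for the moment, and put $n=r-1$ and $e=rxr^{-1}-x$. Using (5.3) and the fact that $r$ commutes with $n$, we find
$$-e=[xr^{-1},n]=[x,r^{-1}n]+[r^{-1},n(x-1)]\equiv[y,n]\pmod{C'}.$$
In particular $e\in C$. Also $e$ is traceless and $\kappa=1+ex^{-1}$, so (5.4) gives $\kappa^0\equiv e$. Thus $\kappa_i^0\equiv-[y_i,r_i-1]\pmod{C'}$.

The identity (2.1) says that $\prod_ih_{i-1}\kappa_ih_{i-1}^{-1}=1$. By (5.5) we conclude that $\sum_i[y_i,r_i-1]\in C'$. Write this sum as $\sum_i[y_i,n_i]$ with $n_i\in I'$, and define
$$\gamma_i=(r_i-1-n_i)^0 .$$
These elements satisfy (5.2). Since $r_i^0=\frac12(1+r_i^{-1})(r_i-1)$, we have $\gamma_i\equiv r_i-1\pmod{I'}$.

Let $I_1$ be the two-sided ideal generated by the $\gamma_i$. Then $I=I_1+\mathfrak aI+I\mathfrak a$. Iterating this equation $2g+1$ times gives $I=I_1+\mathfrak mI$. By Nakayama's lemma, $I=I_1$. ∎

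**Lemma 5.6.** *If $d_p(M)\ge2$, there are a specialization $\theta$ and $\theta$-small elements $s_1,\dots,s_{3g-3}$ with $I\subset\sum_ks_kD$.*

**Proof.** We take $\mathcal O=\mathbb F_p[[t]]$. By Lemma 5.1, it suffices to arrange that each $\gamma_i$ lies in $\sum_ks_kD$. The order of the generators plays no part in (5.2), so we may renumber them.

*Case 1: $d_p(M)\ge3$.* We may assume that $x_1,x_2,x_3$ are independent in $H_1(M;\mathbb F_p)$. Take a homomorphism $\xi$ from $\pi_1(M)$ to the additive group $\mathfrak{sl}_2(\mathbb F_p)$ that sends them to a basis. Choose $\theta$ with
$$\theta(x_i)\equiv1+t\xi(x_i)\pmod{t^2}.$$
Then $\theta(r_i)\equiv1\pmod{t^2}$, so every $\theta(\gamma_i)$ is divisible by $t^2$. Every $\theta(y_i)$ is divisible by $t$, and the $t^{-1}\theta(y_k)$ for $k\le3$ form a basis of $\mathfrak{sl}_2(\mathcal O)$.

By Lemma 3.3 we may write
$$\gamma_i=\sum_{k\le3}s_{ik}y_k\qquad(i>3),$$
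with the $s_{ik}$ all $\theta$-small. For $k\le3$ put $\eta_k=\gamma_k-\sum_{i>3}s_{ik}y_i$. Then $\theta(\eta_k)$ is divisible by $t^2$, so $\eta_k=\sum_{l\le3}s_{kl}y_l$ with $\theta$-small coefficients. Equation (5.2) becomes
$$0=\sum_{k\le3}[y_k,\eta_k]=\sum_{k<l\le 3}(s_{kl}-s_{lk})[y_k,y_l].$$
Hence $s_{kl}=s_{lk}$. We have therefore used only $3(g-3)+6=3g-3$ coefficients.

*Case 2: $d_p(M)=2$.* We may assume that $x_1,x_2$ form a basis of $H_1(M;\mathbb F_p)$. Let $\alpha,\beta$ be the dual basis. As $p$ is odd, $\alpha^2=\beta^2=0$. So $\alpha\beta$ has zero product with all of $H^1(M;\mathbb F_p)$, and $\alpha\beta=0$ by Poincaré duality. This product is the obstruction to lifting $(\alpha,\beta)\colon\pi_1(M)\to\mathbb F_p^2$ to the Heisenberg group of order $p^3$. Thus a lift exists.

In $SL_2(\mathcal O/t^3)$, the matrices $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)$ have order $p$ and commute with their commutator. They therefore define a homomorphism from the Heisenberg group. Choose $\theta$ to lift the resulting map $\pi_1(M)\to SL_2(\mathcal O/t^3)$.

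Now every $\theta(\gamma_i)$ is divisible by $t^3$. With $z=[y_1,y_2]$, the matrices $t^{-1}\theta(y_1)$, $t^{-1}\theta(y_2)$, $t^{-2}\theta(z)$ form a basis of $\mathfrak{sl}_2(\mathcal O)$. By Lemma 3.3 we may write
$$\gamma_i=s_{i1}y_1+s_{i2}y_2+s_{i3}z\qquad(i>2),$$
with $\theta(s_{i1}),\theta(s_{i2})\in t^2\mathcal O$ and $\theta(s_{i3})\in t\mathcal O$. Put
$$\eta_1=\gamma_1-\sum_{i>2}\bigl(s_{i1}y_i+s_{i3}[y_2,y_i]\bigr),\qquad \eta_2=\gamma_2-\sum_{i>2}\bigl(s_{i2}y_i+s_{i3}[y_i,y_1]\bigr).$$
Both $\theta(\eta_k)$ are divisible by $t^3$, so $\eta_k=s_{k1}y_1+s_{k2}y_2+s_{k3}z$ with $\theta$-small coefficients. By (5.2) and the Jacobi identity,
$$0=[y_1,\eta_1]+[y_2,\eta_2]=(s_{12}-s_{21})[y_1,y_2]+s_{13}[y_1,z]+s_{23}[y_2,z].$$
Hence $s_{12}=s_{21}$ and $s_{13}=s_{23}=0$. This leaves $3(g-2)+3=3g-3$ coefficients. ∎

## 6. Free subgroups

In this section $p$ is any prime. A free subgroup supplies approximate representations of any desired accuracy, at the cost of passing to an open subgroup. The point of the next proof is that the accuracy we need does not depend on that subgroup.

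**Lemma 6.1.** *Let $F$ be a closed subgroup of $G_p(M)$ that is free pro-$p$ of rank 2. Then there is an open subgroup $N\supset F$ for which the hypotheses of Lemma 4.3 hold, with $N$ in place of $G$.*

**Proof.** Let $\Lambda=\mathfrak{sl}_2(\mathbb Z_p)$, let $v$ be the $p$-adic valuation, and put
$$U_0=\begin{pmatrix}1&p\\0&1\end{pmatrix},\qquad V_0=\begin{pmatrix}1&0\\p&1\end{pmatrix}.$$
These matrices generate a free group. Its second derived subgroup is non-abelian, so it does not consist of unipotent matrices. Choose $w$ in the second derived subgroup of the free group on two letters with $\operatorname{tr}w(U_0,V_0)\ne2$.

There is an integer $c\ge0$ such that the following hold for $(U,V)=(U_0,V_0)$.

(a) $v(\operatorname{tr}w(U,V)-2)\le c$.

(b) The span of $U-U^{-1}$, $V-V^{-1}$ and $UV-(UV)^{-1}$ contains $p^c\Lambda$.

(c) $(1-\operatorname{Ad}U)\Lambda+(1-\operatorname{Ad}V)\Lambda$ contains $p^c\Lambda$.

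Indeed, the three matrices in (b) are independent, and over $\mathbb Q_p$ the two summands in (c) are the upper and lower triangular subalgebras. By Nakayama's lemma, (a)–(c) continue to hold for all $U,V\in SL_2(\mathbb Z_p)$ congruent to $U_0,V_0$ modulo $p^{c+1}$. Set $n=11c+9$.

Let $a,b$ be a basis of $F$, and map $F$ to $SL_2(\mathbb Z/p^n)$ by $a\mapsto U_0$ and $b\mapsto V_0$. Choose an open normal subgroup $H$ of $G_p(M)$ such that $H\cap F$ lies in the kernel, and put $N=FH$. Our map extends to $N$, since $N/H=F/(H\cap F)$.

Take an Artin presentation of $N$, and apply the notation of §§3–4 to it. Choose a specialization $\theta\colon R\to\mathbb Z_p$ lifting $\Phi\to N\to SL_2(\mathbb Z/p^n)$. Then
$$\theta(r_i)\equiv1\pmod{p^n}.$$
Lift $a$ and $b$ to elements of $\Phi$, denoted by the same letters. The pair $(\theta(a),\theta(b))$ satisfies (a)–(c). Put
$$u=w(a,b),\qquad j=\operatorname{tr}u-2,$$
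$$z_1=a-a^{-1},\qquad z_2=b-b^{-1},\qquad z_3=ab-(ab)^{-1}.$$
By (a), $v(\theta(j))\le c$, so $j\ne0$.

Since $\theta(2+\operatorname{tr}r_i)\equiv4\pmod{p^n}$, we may define traceless elements
$$\zeta_i=\frac{r_i-r_i^{-1}}{2+\operatorname{tr}r_i}\in A_\theta D.$$
They satisfy $r_i-1=\zeta_i(r_i+1)$ and $\theta(\zeta_i)\in p^{n-2}\Lambda$. By Lemma 3.3 and (b),
$$\zeta_i=\sum_{k=1}^3q_{ik}z_k,\qquad q_{ik}\in A_\theta,\qquad v(\theta(q_{ik}))\ge n-2-c. \tag{6.2}$$

We now use (2.1) to eliminate three of the $q_{ik}$. Write $x_i'=r_ix_ir_i^{-1}$, so that $x_i'-x_i=[r_i-1,x_i]r_i^{-1}$. Expand $x_1'\cdots x_g'-x_1\cdots x_g=0$ as a telescoping sum, and multiply on the right by $h_g^{-1}$. The result is $\sum_i\mu_i(\zeta_i)=0$, where
$$\mu_i(z)=x_1'\cdots x_{i-1}'\,[z(r_i+1),x_i]\,r_i^{-1}h_i^{-1}.$$
Each $\mu_i$ is $L$-linear and preserves $D$. Hence
$$\sum_{i,k}m_{l,ik}\,q_{ik}=0\quad(l=1,2,3),\qquad\text{where } m_{l,ik}=\operatorname{tr}\bigl(z_l\mu_i(z_k)\bigr)\in A. \tag{6.3}$$

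We claim that the $3\times3g$ matrix $(m_{l,ik})$ has a $3\times3$ minor $\Delta$ with $v(\theta(\Delta))\le9c+6$. Modulo $p^n$, the matrix $\theta(\mu_i(z_k))$ is congruent to
$$\nu_{ik}=2\bigl(\operatorname{Ad}\theta(h_{i-1})-\operatorname{Ad}\theta(h_i)\bigr)\theta(z_k).$$
Let $\Lambda'=\sum_i\bigl(\operatorname{Ad}\theta(h_{i-1})-\operatorname{Ad}\theta(h_i)\bigr)\Lambda$. The elements $h\in\Phi$ with $(1-\operatorname{Ad}\theta(h))\Lambda\subset\Lambda'$ form a closed subgroup. It contains every $h_i$, so it is all of $\Phi$. By (c), $\Lambda'\supset p^c\Lambda$. By (b), the span of the $\nu_{ik}$ contains $2p^c\Lambda'$, and hence $p^{2c+1}\Lambda$.

The dual of $\Lambda$ under the trace form lies in $\frac12\Lambda$. So, by (b) again, the image of the map
$$\Lambda\to\mathbb Z_p^3,\qquad \nu\mapsto\bigl(\operatorname{tr}(\theta(z_l)\nu)\bigr)_{l=1,2,3}$$
contains $p^{c+1}\mathbb Z_p^3$. The images of the $\nu_{ik}$ therefore span a lattice containing $p^{3c+2}\mathbb Z_p^3$, and some three of them have a determinant of valuation at most $9c+6$. These images are congruent modulo $p^n$ to the columns of $(\theta(m_{l,ik}))$. Since $n>9c+6$, the claim follows.

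Let $s_1,\dots,s_{3g-3}$ be the elements $q_{ik}/(j\Delta)$, where $(i,k)$ runs over the columns not used in $\Delta$. By (6.2), their images under $\theta$ have valuation at least
$$(n-2-c)-c-(9c+6)=1,$$
so they are $\theta$-small. Cramer's rule applied to (6.3) shows that the three remaining $q_{ik}$ also lie in $j\sum_ls_lA$. Thus every $\zeta_i$ lies in $j\sum_ls_lD$, and so does $I$. ∎

## 7. Proofs of theorems

We use the following theorem of Zelmanov [28]. If a finitely generated pro-$p$ group $N$ has $d=\dim H^1(N;\mathbb F_p)\ge2$ and $\dim H^2(N;\mathbb F_p)<d^2/4$, then $N$ contains a closed non-abelian free pro-$p$ subgroup.

By (2.2), this applies to any open subgroup of $G_p(M)$ that needs at least five generators. If there is no such subgroup, then $G_p(M)$ has finite rank, which is equivalent to being $p$-adic analytic [8]. Therefore *either $G_p(M)$ is $p$-adic analytic, or it contains a closed free pro-$p$ subgroup of rank 2.*

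**Theorem 7.1.** *Let $M$ be a 3-manifold and $p$ a prime such that $G=G_p(M)$ is infinite. Then some open subgroup of $G$ has an infinite representation in $SL_2(K)$ for some local field $K$. In particular, $G$ has an infinite representation over $K$.*

**Proof.** If $G$ contains a closed free pro-$p$ subgroup of rank 2, the first statement follows from Lemmas 6.1 and 4.3.

Otherwise $G$ is analytic of some dimension $d\ge1$. An open uniform subgroup has $d$ generators and needs $\binom d2$ relations [8, Theorem 4.35]. So $d\le3$ by (2.2). A non-zero Lie algebra of dimension at most 3 over $\mathbb Q_p$ either maps onto $\mathbb Q_p$ or is a form of $\mathfrak{sl}_2$. In both cases it has a non-zero homomorphism to $\mathfrak{sl}_2(K)$ for some finite extension $K$ of $\mathbb Q_p$. This integrates to an infinite representation of an open subgroup.

The second statement follows by inducing the representation to $G$. ∎

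**Theorem 7.2.** *Let $p$ be odd and $d_p(M)\ge2$. Then there is an infinite representation $\rho\colon G_p(M)\to SL_2(K)$ for some local field $K$. If $M$ is irreducible and not Haken, then $K$ has characteristic zero, so $G_p(M)$ has an infinite $p$-adic analytic quotient. If all cyclic covers of $M$ of $p$-power degree are rational homology spheres, then $\rho$ is absolutely irreducible.*

**Proof.** Lemmas 5.6 and 4.2 give $\rho$. The image of $\pi_1(M)$ is dense in that of $G$, so it too is infinite.

Suppose that $K$ has characteristic $p$. Every eigenvalue $\lambda$ of an element of the image satisfies $\lambda^{p^n}\to1$. So $\lambda=1$ if $\lambda$ is algebraic over $\mathbb F_p$. A finitely generated unipotent group in characteristic $p$ is finite. Hence some element of $\pi_1(M)$ has a trace $\tau$ that is transcendental over $\mathbb F_p$.

The matrix entries of $\rho(\pi_1(M))$ generate a finitely generated field, which has a discrete valuation that is negative on $\tau$. Then $\pi_1(M)$ acts on the associated tree without inversions and without a global fixed point. It follows that $M$ is reducible or Haken [6, §2].

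Finally, suppose that $\rho$ becomes triangular over an extension of $K$, with diagonal entries $\chi$ and $\chi^{-1}$. If $\chi$ is infinite, then $b_1(M)>0$. Otherwise $\operatorname{Ker}\chi$ corresponds to a cyclic cover of $p$-power degree. Its image under $\rho$ is infinite and abelian, so this cover has positive first Betti number. ∎

**Theorem 7.3.** *Suppose that $G=G_p(M)$ is not $p$-adic analytic. Then $G$ has $p$-adic analytic quotients of arbitrarily large dimension, or some open subgroup of $G$ has an infinite representation in $SL_2$ of a local field of characteristic $p$.*

**Proof.** Assume that the second alternative fails. Given an analytic quotient $G/H$, we find one of larger dimension.

Let $F_0\subset G$ be a closed free pro-$p$ subgroup of rank 2. The closed subgroup $F_0\cap H$ is again free pro-$p$. It is neither trivial nor procyclic, since $F_0/(F_0\cap H)$ is analytic and $F_0$ is not. So $H$ contains a closed free pro-$p$ subgroup $F$ of rank 2.

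By Lemmas 6.1 and 4.3, some open subgroup $N\supset F$ has a representation over $\mathbb Q_p$ that is infinite on $F$. Inducing it gives $\sigma\colon G\to GL_m(\mathbb Q_p)$ with $\sigma(H)$ infinite. The image of $G$ in $G/H\times GL_m(\mathbb Q_p)$ is analytic. It maps onto $G/H$ with infinite kernel, so it has larger dimension. ∎

**Theorem 7.4.** *Let $\Gamma$ be a trivalent graph without bridges, with $b_1(\Gamma)\ge5$, embedded in a homology 3-sphere. Then $G(\Gamma)$ has an infinite representation over a local field of residue characteristic 2.*

**Proof.** Since $G_2(\tilde M)$ is open in $G(\Gamma)$, Theorem 7.1 and induction reduce us to showing that $G(\Gamma)$ is infinite.

Suppose that it is finite. The corresponding branched cover is then a mod 2 homology 3-sphere, on which $G(\Gamma)$ acts faithfully and preserves orientation. Each non-trivial element has a fixed set that is empty or one-dimensional.

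By Dotzel and Hamrick [9], if a finite $p$-group acts on a mod $p$ homology $n$-sphere, then it acts orthogonally on $S^n$ so that each subgroup has a fixed set of the same dimension. We obtain a representation of $G(\Gamma)$ on $\mathbb R^4$ in which each non-trivial element fixes a subspace of dimension 0 or 2. This embeds $G(\Gamma)$ in $SO(4)$.

The inverse image of $G(\Gamma)$ in $SU(2)\times SU(2)$ is an extension of one finite subgroup of $SU(2)$ by another. It is therefore generated by four elements. But $G(\Gamma)$ needs $b_1(\Gamma)\ge5$ generators. ∎

**Theorem 7.5.** *Let $\Pi$ be a Poincaré duality group of dimension 3 with infinitely many subgroups of finite index. Then some subgroup of finite index has a homomorphism with infinite image to $SL_2$ of a field. Consequently $\Pi$ contains a non-abelian free group, or has a subgroup of finite index that maps onto $\mathbb Z$.*

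**Proof.** We may assume that $\Pi$ is orientable. We first show, by a standard surgery argument, that for each $p$ its pro-$p$ completion is $G_p(M)$ for some 3-manifold $M$.

Represent the fundamental class by a map $f\colon M\to K(\Pi,1)$. Since $\Pi$ is finitely generated, we can make $f$ surjective on $\pi_1$ by adding summands $S^1\times S^2$. Suppose that $f$ is not injective on $H_1(\,\cdot\,;\mathbb F_p)$. Then a non-zero element of the kernel is represented by a knot $k$ whose image is null-homotopic. Perform an integral surgery on $k$. The map extends over the trace of the surgery, so the new map still has degree one and is surjective on $\pi_1$.

Since $[k]\ne0$ modulo $p$, duality shows that the meridian of $k$ vanishes in $H_1(M-k;\mathbb F_p)$. So the surgery lowers $d_p(M)$ by one. After finitely many steps, $f$ is an isomorphism on $H_1(\,\cdot\,;\mathbb F_p)$. Having degree one, it is also onto on $H_2(\,\cdot\,;\mathbb F_p)$. By Stallings' theorem [25], these two properties imply that $f$ induces an isomorphism of pro-$p$ completions.

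The same argument applies to every subgroup of finite index in $\Pi$. If one of them has an infinite pro-$p$ completion for some $p$, Theorem 7.1 gives the required homomorphism.

Suppose instead that all these completions are finite. By the Remark in §1, they are all generated by two elements. Hence so is every subgroup of prime-power order in every finite quotient of $\Pi$. A finite group whose Sylow subgroups have $d$ generators has $d+1$ generators [12], [16]. So all subgroups of finite quotients of $\Pi$ have three generators.

By Mann and Segal [18], a finitely generated residually finite group with such a uniform bound is virtually solvable. Thus the largest residually finite quotient of $\Pi$ is virtually solvable, and it is infinite by hypothesis. It therefore has a subgroup of finite index that maps onto $\mathbb Z$. This contradicts our supposition.

The last statement follows from the Tits alternative [26], since an infinite finitely generated virtually solvable group has a subgroup of finite index that maps onto $\mathbb Z$. ∎
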